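\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bd}{\partial}
\newcommand{\bbd}{\bar{\partial}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}

\title{Weinstein fillings and Donaldson hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53D35. Secondary: 14M10, 53D12.}
\keywords{Symplectic, Donaldson hypersurface, Weinstein filling, complete intersection}

\begin{document}

\renewcommand{\theenumi}{\roman{enumi}}

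\begin{abstract}
We determine when two polarized projective manifolds, of any dimension, have
symplectomorphic hypersurfaces in all sufficiently divisible degrees. The
condition is purely homotopy theoretic. It follows that in every dimension
there are arbitrarily many complete intersections with different multidegrees
and the same underlying symplectic manifold.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $(Y,\omega)$ be a closed symplectic manifold with $[\omega]/2\pi$
integral. Donaldson \cite{Do96} showed that large multiples of this class are
dual to symplectic hypersurfaces, and Auroux \cite{Au97} showed that the
hypersurfaces so constructed are unique up to isotopy once the degree is
large. They are therefore invariants of $(Y,\omega)$, and Donaldson suggested
using them to tell symplectic manifolds apart (see the last section of
\cite{Au97}). This raises the problem of deciding how much of $Y$ they
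remember.

We solve this problem for projective manifolds and sufficiently divisible
degrees. Here $\omega$ is the curvature form of an ample line bundle $L$, and
the hypersurfaces are the smooth members of $|L^k|$, with any K\"ahler form in
the class $2\pi c_1(L)$. To state the answer, recall that a map is
$n$-connected if it is bijective on $\pi_j$ for $j<n$ and surjective on $\pi_n$.

\begin{definition}\label{def:type}
Let $Y_0,Y_1$ be connected projective manifolds of complex dimension
$n+1\ge2$, with ample line bundles $L_0,L_1$. They have the same type if there
are a CW complex $B$, a line bundle $\cL$ and a stable complex vector bundle
$\tau$ over $B$, and $n$-connected maps $f_i:Y_i\to B$, such that:
\begin{enumerate}
\item $f_i^*\cL\cong L_i$, and $f_i^*\tau$ is stably isomorphic to $TY_i$.
\item The two classes $f_{i*}(c_1(L_i)\cap[Y_i])\in H_{2n}(B;\Q)$ are equal.
\end{enumerate}
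\end{definition}

This holds, for instance, if some homotopy equivalence $Y_0\to Y_1$ matches
the line bundles and the stable complex tangent bundles. Our main result is

\begin{theorem}\label{thm:main}
The following conditions are equivalent:
\begin{enumerate}
\item $(Y_0,L_0)$ and $(Y_1,L_1)$ have the same type.
\item There is $k_0\ge 1$ such that, for every positive multiple $k$ of $k_0$,
the smooth members of $|L_0^k|$ and $|L_1^k|$ are symplectomorphic by a map
which matches $L_0$ with $L_1$.
\item For some $k\ge1$ there is a homotopy equivalence between smooth members
of $|L_0^k|$ and $|L_1^k|$ which matches $L_0$ with $L_1$ and matches the
stable complex tangent bundles.
\end{enumerate}
\end{theorem}

In these degrees, then, no symplectic invariant of the hypersurfaces can
separate two manifolds of the same type. The most concrete case is that of
complete intersections. Write $X_n(\mathbf d)$ for a smooth complete
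intersection of complex dimension $n$ and multidegree $\mathbf d=(d_j)$,
$d_j\ge2$, with the Fubini--Study form.

\begin{theorem}\label{thm:ci}
The manifolds $X_n(\mathbf d,k)$ and $X_n(\mathbf d',k)$ are symplectomorphic
for all sufficiently divisible $k$ if and only if
\begin{equation}\label{eq:data}
\prod d_j=\prod d_j',\qquad
\sum (d_j^{\,i}-1)=\sum (d_j'^{\,i}-1)\quad (1\le i\le n).
\end{equation}
For every $n$ there are arbitrarily large sets of different multidegrees whose
$n$-dimensional complete intersections are all symplectomorphic.
\end{theorem}

Libgober and Wood \cite{LW} found diffeomorphic complete intersections with
different multidegrees. The smooth classification, which is the subject of
Sullivan's conjecture, has been pursued in \cite{Kr,CN,Sh}. Those results rest
on surgery and give no control of symplectic forms, and we know of no earlier
symplectomorphic examples with $n\ge3$. For complex surfaces, diffeomorphisms
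or symplectomorphisms between particular deformation families were found by
Catanese and Wajnryb \cite{CW}, by Catanese \cite{Ca}, and very recently by
Akhmedov, Auroux and Katzarkov \cite{AAK}. Definition \ref{def:type} is
modeled on Kreck's stable classification of smooth manifolds \cite{Kr}.

The construction which drives the proof comes from Auroux, Mu\~noz and Presas
\cite{AMP}. They prescribe a Lefschetz pencil along a Lagrangian submanifold
by complexifying data given on it and multiplying by sections concentrated
along it, as in \cite{AGM}. In Section \ref{sec:adapted} we do this along
isotropic discs, with a function that vanishes on them. The hypersurface is
then forced to contain the discs, which are Lagrangian in it. In this way any
Weinstein handles allowed by homotopy theory can be found inside a
hypersurface of high degree. Related constructions appear in
\cite{DS,Ve}, and Gayet \cite{Ga} has realized real affine hypersurfaces as
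Lagrangians in projective hypersurfaces.

The handles that we need are supplied by Theorem \ref{thm:stable}: two bordant
Weinstein fillings of a contact manifold become equivalent when one and the
same cobordism is attached to both. We deduce this in Section \ref{sec:stable}
from the theorems of Borman--Eliashberg--Murphy \cite{BEM} and Honda--Huang
\cite{HH}. It is an analogue, in all dimensions, of Auroux's stable
classification of Lefschetz fibrations \cite{Au05}. It should also be compared
with Lazarev's maximal Weinstein domains \cite{La}, where the two cobordisms
are allowed to differ. In Section \ref{sec:sheets} we use these results to
exchange the sheets of a branched cover one at a time. The induction on the
dimension is carried out in Section \ref{sec:induction}, and complete
intersections are treated in Section \ref{sec:ci}.

The proof gives no bound on $k_0$. It does not cover the other degrees, nor
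symplectic manifolds which are not projective.

\section{Symplectic tools}\label{sec:tools}

Fix a connected CW complex $B$ with a hermitian line bundle $\cL$ and a stable
complex vector bundle $\tau$. Let $B'$ be the unit circle bundle of $\cL$. We
usually omit pullbacks of bundles from the notation, and we set
$d^c\varphi=-d\varphi\circ J$.

\begin{definition}\label{def:polarized}
A polarized manifold is a closed symplectic manifold $(X,\omega)$ with a
hermitian line bundle $L$ and a connection of curvature $-i\omega$. A
$\tau$-structure on it consists of a map $f:X\to B$, an isomorphism
$L\cong f^*\cL$, and a stable complex isomorphism $TX\cong f^*\tau$. Two
polarized manifolds with $\tau$-structures are equivalent, $X_0\sim X_1$, if
they are the ends of a smooth one-parameter family of such.
\end{definition}

Apply Gray's argument to the connection forms on the circle bundles of a
family. It is $S^1$-equivariant, so an equivalence yields a symplectomorphism
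covered by a connection-preserving isomorphism of line bundles, together with
a homotopy of $\tau$-structures. A projective manifold with an ample line
bundle is polarized, uniquely up to equivalence. The transverse zero set of a
section of $L^k$, if symplectic, inherits a $(\tau-\cL^k)$-structure.

A $\tau$-structure on a Liouville domain $(W,\lambda)$ is defined in the same
way, using the trivial bundle with connection $d-i\lambda$. It amounts to a
map $W\to B'$ and a stable isomorphism $TW\cong\tau$. As $\cL$ is trivialized
over $B'$, adding powers of $\cL$ to $\tau$ makes no difference here. The
contact boundary $(M,\xi)$ inherits a $\tau$-structure from
$TW|_M=\xi\oplus\C$, and $W$ is called a \emph{filling} of $M$. The
identification of $\bd W$ with $M$, including the $\tau$-structure, is part of
the data. Two fillings of $M$ are \emph{equivalent} if they are joined by a
smooth family of fillings of $M$. When a Liouville domain moves in a family,
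we identify the boundaries by Gray's theorem.

A \emph{subdomain} of $X$ is a compact codimension zero submanifold $W$ with a
trivialization of $L|_W$ whose connection form makes $W$ a Liouville domain.
Let $(W',\lambda')$ be another filling of $\bd W$. Remove the interior of $W$
and glue in $(W',\epsilon\lambda')$, for small $\epsilon$, inserting the piece
of the symplectization that lies between the two contact forms. The result
$X\langle W'\rangle$ is a polarized manifold with a $\tau$-structure.

\begin{lemma}\label{lem:replace}
This operation has the following properties:
\begin{enumerate}
\item The equivalence class of $X\langle W'\rangle$ is constant when $X,W,W'$
vary in families, and $X\langle W\rangle\sim X$.
\item It is also unchanged if the gluing of $\tau$-structures along $\bd W$ is
modified by a loop of rotations of a trivial line summand.
\item Suppose that $W$ lies in a larger subdomain $W\cup P$, and that
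$W\cup P$ and $W'\cup P$ are equivalent fillings. Then
$X\langle W'\rangle\sim X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The construction depends smoothly on its data, and the Liouville flow
identifies $X\langle W\rangle$ with $X$. This gives (i). The loop in (ii)
extends over $W'$. For (iii), replacing $W$ by $W'$ is the same as replacing
$W\cup P$ by $W'\cup P$, so (i) applies.
\end{proof}

Two fillings $W_0,W_1$ of $M$, of real dimension $2n$, define a bordism class
$$\delta(W_0,W_1)=[W_0\cup_M-W_1]\in\Omega_{2n}(B',\tau).$$
Here $\Omega_*(B',\tau)$ is the bordism group of manifolds with a map to $B'$
and a stable real isomorphism of the tangent bundle with $\tau$. By the
Pontryagin--Thom construction and Serre's theorem, the fundamental class gives
\begin{equation}\label{eq:rational}
\Omega_*(B',\tau)\otimes\Q\cong H_*(B';\Q),
\end{equation}
and likewise for $B$.

Our fillings arise as follows. Let $Z\subset\CP^r$ be a connected projective
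manifold of dimension $n\ge1$ with a $\tau$-structure, where
$L=\mathcal O(1)$. Assume that $Z$ is transverse to the hyperplane $x_0=0$,
and call the intersection $C$. Use affine coordinates $x\in\C^r$ on
$Z^\circ=Z-C$, chosen generically and scaled so that $|x|^2$ has no critical
point on $Z^\circ\cap\{|x|\ge\frac12\}$. With $L$ trivialized by $x_0$,
$$W=Z^\circ\cap\{|x|\le\tfrac12\}$$
is a Weinstein subdomain. Let $Z_\sigma$ be the image of $Z$ under
$x\mapsto\sigma x$. As $\sigma\to0$ it converges to the cone over $C$,
smoothly away from the vertex. This identifies $\bd W$ with the circle bundle
$M$ of $C$, with the contact structure given by the connection and the
$\tau$-structure coming from $C$.

Hence, for two such manifolds, an equivalence $C_0\sim C_1$ makes $W_0$ and
$W_1$ into fillings of the same $M$. The class $\delta(W_0,W_1)$ only involves
the complements of tubular neighborhoods of the $C_i$, as smooth manifolds
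with $\tau$-structures. So it is defined without reference to the projective
embeddings, and it is constant in families.

\begin{lemma}\label{lem:connected}
If $Z\to B$ is $n$-connected, then $W\to B'$ is $n$-connected and $M\to B'$ is
$(n-1)$-connected.
\end{lemma}

\begin{proof}
The circle bundle $Z'$ of $Z$ maps to $B'$ by an $n$-connected map. The
argument of $x_0$ is an open book on $Z'$ with page $W$, which has handles of
index at most $n$. So $Z'$ is obtained from $W\times[0,1]$ by attaching
handles of index at least $n+1$. Similarly $W$ is obtained from a collar of
$M$ by attaching handles of index at least $n$.
\end{proof}

We will use Gromov's $h$-principle \cite[Chapter 7]{CE}: a formal isotropic
immersion into a contact manifold, genuine near a closed set, is homotopic
relative to that set to a $C^0$-close isotropic immersion. We also need the
existence and uniqueness of Donaldson's sections, in the following form.

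\begin{theorem}[\cite{Do96}; Theorem 2 and Section 4 of \cite{Au97}]\label{thm:DA}
Let $(C,L)$ be polarized, and let $J_t$ be a path of compatible almost complex
structures with $J_0,J_1$ integrable. There are $\eta,\kappa>0$ such that, for
large $k$, there is a smooth path $g_t$ of sections of $L^k$, holomorphic for
$t=0,1$, with
$$|g_t|\le\kappa,\qquad|\nabla g_t|\le\kappa\sqrt k,\qquad
|\bbd_{J_t}g_t|\le\kappa,$$
and with $|\bd_{J_t}g_t|\ge\eta\sqrt k$ wherever $|g_t|\le\eta$.
\end{theorem}

When $C$ is a finite set we simply take $|g_t|=1$.

\section{Stabilization of Weinstein fillings}\label{sec:stable}

The aim of this section is to prove

\begin{theorem}\label{thm:stable}
Let $W_0,W_1$ be Weinstein fillings of $M$, of dimension $2n\ge2$, with
$\delta(W_0,W_1)=0$. Then there is a Weinstein cobordism $P$ with a
$\tau$-structure, with negative end $M$, such that $W_0\cup P$ and $W_1\cup P$
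are equivalent fillings of $\bd_+P$. If $M\to B'$ is $(n-1)$-connected, then
$P$ can be chosen to consist of $n$-handles only.
\end{theorem}

Two results of contact topology are needed. The first is the existence
$h$-principle.

\begin{theorem}[Theorem 1.1 in \cite{BEM}]\label{thm:BEM}
An almost contact structure which is genuine near a closed set is homotopic,
relative to that set, to a contact structure.
\end{theorem}

The second is the existence of partial open books. It is Corollary 1.3.2 in
\cite{HH}; see also \cite{BHH}, and \cite{HKM} for dimension three.

\begin{theorem}\label{thm:HH}
Let $N$ be a compact connected contact manifold with Weinstein convex
boundary, divided along $M$ into two Weinstein domains $W_0$ and $W_1$. Then
$N$ is supported by a partial open book with Weinstein pages. That is, up to
rounding corners,
$$N=(S\times[0,1])\cup(P\times[1,2])\cup(\bd S\times D^2),$$
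where $S$ is a Weinstein domain and $P$ is a Weinstein cobordism from $M$ to
$\bd S$. A contact form restricts to Liouville forms on the pages $S\times\{t\}$
and $P\times\{t\}$, and the pieces are glued according to decompositions
$$S\times\{0\}=W_0\cup(P\times\{2\}),\qquad
S\times\{1\}=W_1\cup(P\times\{1\}),$$
which hold up to Liouville homotopy of the $W_i$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We may assume that the Liouville forms $\lambda_0,\lambda_1$ agree near $M$.
By hypothesis there is a compact connected manifold $N^{2n+1}$ with
$$\bd N=W_0\cup(M\times[0,1])\cup W_1,$$
with a map to $B'$ and a stable isomorphism $TN\cong\tau$ extending the given
ones. Near $\bd N$ we use the contact form $dt+\lambda_i$. Here $t$ is the
coordinate on $[0,1]$, and it is extended to collars of $W_0$ and $W_1$.

The stable complex structure of $N$ extends that of this contact structure.
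The map
$$SO(2n+1)/U(n)=SO(2n+2)/U(n+1)\longrightarrow SO/U$$
is $(2n+1)$-connected. So the stable structure comes from an almost contact
structure on $N$ which is the given one near $\bd N$. By Theorem
\ref{thm:BEM} we get a contact structure $\xi_N$, with a stable complex
isomorphism $\xi_N\cong\tau$ extending the one near $\bd N$. After rounding
corners, $\bd N$ is Weinstein convex with halves $W_0,W_1$.

Now apply Theorem \ref{thm:HH}. Projection along the Reeb field identifies the
tangent bundle of each page with $\xi_N$, so the pages have $\tau$-structures.
The families $S\times\{t\}$ and $W_1\cup(P\times\{t\})$ form a path from
$W_0\cup(P\times\{2\})$ to $W_1\cup(P\times\{2\})$.

We must check that the $\tau$-structures can be kept constant along $M$ and
$\bd S$. Near $M\times[1,2]$ and near $\bd S\times D^2$, the bundle $\xi_N$ is
the sum of the contact distribution of $M$, or of $\bd S$, and a trivial line.
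We may take the $\tau$-structure of $N$ there to be pulled back from $M$, or
from $\bd S$. The identification with the pages then only rotates the trivial
line, by an angle depending on $t$. Such a loop of rotations extends over the
whole page, acting on a trivial summand. We undo it first along $M$, by
correcting the family $P\times\{t\}$, and then along $\bd S$, by correcting
the whole path. This proves the first assertion.

For the second, note that we are free to attach further handles, with
$\tau$-structures, on top of $P$. Order the handles of $P$ by index, and
suppose that the first one, $H$, has index $j<n$. Let $M_+$ be the contact
manifold obtained after attaching $H$. The core of $H$ defines an element of
$\pi_j(B',M)=0$. Hence a parallel copy of the core, completed by a disc in
$M$, gives a map $S^j\to M_+$ which is null-homotopic in $B'$. By general
position it meets the belt sphere of $H$ once, transversely.

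The null-homotopy and the $\tau$-structure give a stable trivialization of the
contact distribution along $S^j$. Since $j\le n-1$, it comes from a formal
isotropic structure on $S^j$ with framed normal bundle. By the $h$-principle
we can make the sphere isotropic in this formal class. We first make it
isotropic near the intersection point and keep it fixed there, so that it
still meets the belt sphere once. A generic isotropic immersion is embedded,
and it avoids the stable manifolds of the remaining handles, because these are
isotropic too.

Attach a $(j+1)$-handle $H'$ along this sphere. By the choice of the formal
class, the $\tau$-structure extends over $H'$. Since the sphere avoids the
other handles, $H'$ can be viewed either as attached on top of $P$ or as
attached just after $H$. In the second position it cancels $H$
\cite[Proposition 12.22]{CE}. Thus $P\cup H'$ has a presentation with the same
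handles as $P$, except for $H$. Repeating this removes all handles of index
less than $n$.
\end{proof}

\section{Sections adapted to isotropic discs}\label{sec:adapted}

Let $Z,C,W$ be as in Section \ref{sec:tools}, and fix an integer $a\ge1$. The
part of the total space of $L^a\to Z$ lying over $Z^\circ$ is
$$A=Z^\circ\times\C\subset\C^{r+1},$$
with coordinates $(x,w)$. Set
$$\varphi=\frac1{2a}\log\big((1+|x|^2)^a+|w|^2\big),\qquad\lambda=d^c\varphi .$$
The function $\varphi$ is strictly plurisubharmonic on $\C^{r+1}$. The
connection $d-i\lambda$ extends to the pullback of $L$ over the total space of
$L^a$, and $\omega=d\lambda$ extends to a K\"ahler form there.

Let $\cP_m$ be the set of polynomials $F=\sum_{j\le m}F_j(x)w^j$ with
$\deg F_j\le a(m-j)$ and $F_m\ne0$. Such an $F$ is a section of $L^{am}$ on
the total space, with compact zero set $X_F$. We call $F$ \emph{regular} if it
vanishes transversely. The regular polynomials form a dense Zariski open set.
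So the corresponding $X_F$, with their $(\tau+\cL^a-\cL^{am})$-structures, are
all equivalent. We denote them by $X_{a,m}(Z)$. One of them is the $m$-fold
cyclic cover of $Z$ branched along a smooth member of $|L^{am}|$.

Each slice $W\times\{c\}$ is a Liouville domain for $\lambda$. Choose a
positive continuous function $\epsilon(c)$ such that the same is true for the
graph of every holomorphic function $u$ with $\|u-c\|_{C^1(W)}<\epsilon(c)$.

\begin{definition}\label{def:sheet}
A sheet of $F$ is such a graph on which $F$ vanishes, and on which $\bd F/\bd w$
is nowhere zero and has a continuous logarithm.
\end{definition}

Sheets persist under small perturbations of $F$. A sheet is a subdomain of
$X_F$. Deforming $u$ to $0$ and using the logarithm identifies it with the
filling $W$. By Lemma \ref{lem:replace}(ii), the branch of the logarithm will
not matter.

\begin{proposition}\label{prop:adapted}
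Assume that $W\to B'$ is $n$-connected. Let $P$ be a Weinstein cobordism with
a $\tau$-structure, made of $n$-handles attached to $\bd W$. Then there are an
integer $p$ and a polynomial $F\in\cP_p$ with these properties:
\begin{enumerate}
\item For $s\in[0,1]$, the polynomial $F(sx,w)$ has a sheet near
$W\times\{0\}$ which depends continuously on $s$. The roots of $F(0,w)$ are
simple.
\item The transverse part of $\{F=0\}\cap A$ contains a copy of $W\cup P$ as a
subdomain. Its part $W$ is joined to the sheet in (i), for $s=1$, by a family
of subdomains compatible with the identifications with $W$.
\end{enumerate}
The sheet and the subdomain persist under perturbations of $F$ which are small
on a large compact set.
\end{proposition}

\begin{proof}
Let $R$ be the value of $\varphi$ on $\bd W\times\{0\}$. The handles can be
attached simultaneously, along a Legendrian link $\Lambda\subset\bd W$.

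\smallskip\noindent\emph{Step 1: the discs.}
Let $D$ be the union of the cores. As $W\to B'$ is $n$-connected, the map
$D\to B'$ is homotopic relative to $\Lambda$ to one which factors through a
map $u:D\to W$. The $\tau$-structures then give a stable isomorphism
$TD\otimes\C\cong u^*TW$, which is the tautological one along $\Lambda$. We
add the line spanned by $\bd/\bd w$. As the rank is in the stable range, we
obtain an actual isomorphism
\begin{equation}\label{eq:formal}
(TD\otimes\C)\oplus\C\cong u^*TA .
\end{equation}

Now deform $u$ inside $A$, relative to $\Lambda$. On a collar of $\bd D$, let
it follow the Liouville flow of $Z^\circ\times\{0\}$ from $\Lambda$ up to the
level $\varphi=R+4$. Note that $\lambda$ vanishes on this cylinder. By making
$|w|$ large, we can keep the rest of the discs in $\{\varphi>R+3\}$.

Apply the $h$-principle in the contactization of $A\cap\{\varphi>R+3\}$,
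relative to the cylinder, and project back to $A$. This gives an exact
isotropic immersion in the formal class \eqref{eq:formal}. Since
$2n<\dim_\R A$, a generic Hamiltonian perturbation of its branches makes it an
embedding. Call the image $\Delta$, and call $\Delta\cap\{\varphi\le R+3\}$
its \emph{collar}. We have $\lambda|_\Delta=d\theta$ with $\theta=0$ near the
collar. Moreover \eqref{eq:formal} provides a complex linear form $\mu$ on
$TA|_\Delta$, with kernel $T\Delta\oplus JT\Delta$, which equals $dw$ near the
collar.

\smallskip\noindent\emph{Step 2: complexification.}
The components of $\Delta$ are contractible. So $\Delta$ lies in the interior
of a Lagrangian submanifold $\hat\Delta$ of $(\C^{r+1},\omega)$ which retracts
onto it, and $\theta$ extends to a primitive of $\lambda|_{\hat\Delta}$. As
$\hat\Delta$ is maximally totally real, every smooth function on it has an
\emph{almost holomorphic} extension, that is, one whose $\bbd$ vanishes to
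infinite order along $\hat\Delta$. We use two such extensions.

First extend $\mu$ to a complex linear form on $T\C^{r+1}|_\Delta$, still
equal to $dw$ near the collar. Choose a function on $\hat\Delta$ which
vanishes on $\Delta$, has differential $\mu$ along $\Delta$, and equals $w$
near the collar. Let $\ell$ be an almost holomorphic extension which equals
$w$ near the collar. Setting $\ell=w$ near $W\times\{0\}$, we get a function
defined near
$$K=(W\times\{0\})\cup\Delta .$$
Near $K$ the set $\Sigma=\{\ell=0\}\cap A$ is a symplectic hypersurface of $A$
in which $\Delta$ is Lagrangian. Hence every neighborhood of $K$ in $\Sigma$
contains a copy of $W\cup P$. Its Liouville form differs from $\lambda$ by the
differential of a function vanishing on $W$, because $\theta=0$ on the collar.
By Step 1, the $\tau$-structure induced on it by $d\ell$ is homotopic to the
given one relative to $W$.

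Next let $h_0$ be an almost holomorphic extension of
$(\varphi+i\theta)|_{\hat\Delta}$. Since $d\theta=d^c\varphi$ on $\hat\Delta$,
the function $\varphi-\re h_0$ vanishes along $\hat\Delta$ together with its
differential. Its Levi form there is that of $\varphi$. So it is bounded below
by a positive multiple of $d^2$, where $d$ is the distance to $\hat\Delta$.
Choose $\rho\ge0$ on $\hat\Delta$ with zero set $\Delta$, and let $\tilde\rho$
be an almost holomorphic extension. Then $\re\tilde\rho=\rho+O(d^2)$, where
$\rho$ is extended by the tubular projection along $JT\hat\Delta$. For small
$\epsilon>0$, the function $h=h_0-\epsilon\tilde\rho$ therefore satisfies
\begin{equation}\label{eq:peak}
\varphi-\re h\ge\kappa\,(d^2+\rho)\ \text{ near }\Delta,\qquad
h|_\Delta=\varphi+i\theta,
\end{equation}
for some $\kappa>0$.

\smallskip\noindent\emph{Step 3: the polynomial.}
Let $\chi$ be a cut-off function, equal to $1$ near $\Delta$ and supported
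where $\ell$ is defined and \eqref{eq:peak} holds. For large $k$ put
$$\sigma_k=\chi\,\ell\,e^{kh}.$$
We write $O(k^{-\infty})$ for a quantity which, with all its derivatives,
decays faster than every power of $k$. By \eqref{eq:peak} and the flatness of
$\bbd\ell$ and $\bbd h$, we have
$\bbd\sigma_k=O(k^{-\infty})e^{k\varphi}$.

H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} gives a solution of
$\bbd v=\bbd\sigma_k$ on $\C^{r+1}$ with
$$\int|v|^2e^{-2k\varphi}(1+|x|^2+|w|^2)^{-2}\le
\int|\bbd\sigma_k|^2e^{-2k\varphi}.$$
Elliptic estimates on balls of radius $1/k$ show that
$v=O(k^{-\infty})e^{k\varphi}$ on compact sets. Truncating the Taylor series
of the entire function $\sigma_k-v$, we obtain polynomials $T_k$ with
$T_k=\sigma_k+O(k^{-\infty})e^{k\varphi}$ on a fixed large ball. Define
$$F=w+e^{-k(R+2)}\,T_k .$$
On $\{\varphi\le R+1\}\subset\C^{r+1}$, the difference $F-w$ is exponentially
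small. This gives the sheets in (i).

\smallskip\noindent\emph{Step 4: the zero set.}
Let $G=1+\chi e^{k(h-R-2)}$. This function is exponentially close to $1$ on
$W\times\{0\}$. On the collar $h=\varphi$ is real, so the two terms of $G$ do
not cancel. On the rest of $\Delta$ the second term dominates by a factor of
at least $e^k$. It follows that
$$|G|\ge\tfrac12\max\big(1,e^{k(\varphi-R-2)}\big)$$
on the $k^{-2}$-neighborhood of $K$. It also follows that $G$ has a continuous
logarithm on $K$ which is small on $W\times\{0\}$. Now
$$F-G\ell=(w-\ell)+e^{-k(R+2)}(T_k-\sigma_k),$$
and $w-\ell$ vanishes near $K\cap\{\varphi\le R+3\}$. Therefore
\begin{equation}\label{eq:close}
F/G=\ell+O(k^{-\infty})
\end{equation}
on the $k^{-2}$-neighborhood of $K$.

By \eqref{eq:close} and the implicit function theorem, there is an embedding
$\gamma$ of the $k^{-3}$-neighborhood of $K$ in $\Sigma$ into the transverse
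part of $\{F=0\}\cap A$, which differs from the inclusion by $O(k^{-\infty})$.
Moser's vector field for the path $\lambda+t(\gamma^*\lambda-\lambda)$ is
$O(k^{-\infty})$, so its flow is defined on the $k^{-4}$-neighborhood.
Composing $\gamma$ with this flow gives an exact symplectic embedding of a
neighborhood of $K$ in $\Sigma$, still $O(k^{-\infty})$-close to the inclusion.

The image contains a copy of $W\cup P$. The logarithm of $G$ shows that $dF$
and $d\ell$ induce $\tau$-structures on it which are homotopic relative to
$W$. The image of $W$ and the sheet are both $C^\infty$-close to
$W\times\{0\}$, so they are joined by a family of subdomains. This proves
(ii).

Fix $k$. The conditions obtained are open and involve only a compact set.
Adding a very small multiple of $w^p$, for large $p$, and a small generic
constant, we can arrange that $F\in\cP_p$ and that $F(0,w)$ has simple roots.
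\end{proof}

\section{Exchanging the sheets}\label{sec:sheets}

In this section $Z_0,Z_1$ are $n$-dimensional projective manifolds as in
Section \ref{sec:tools}, and an equivalence $C_0\sim C_1$ of
$(\tau-\cL)$-structures is given. So $W_0$ and $W_1$ are fillings of the same
manifold $M$. The weight $a$ is fixed.

Let $q(w)$ be a polynomial of degree $m$ with simple roots, and let
$F\in\cP_m$ be regular for $Z_0$ and close to $q$. Then $F$ has $m$ disjoint
sheets. Denote by $X[b]$ the result of replacing $b$ of them by $W_1$. Ordered
configurations of roots form a connected space, and the non-regular
polynomials lie in a proper subvariety. So $X[b]$ is well defined up to
equivalence, and $X[0]=X_{a,m}(Z_0)$. Define $X'[b]$ in the same way, with the
roles of $Z_0$ and $Z_1$ exchanged.

\begin{proposition}\label{prop:cap}
For all large $m$ the following hold:
\begin{enumerate}
\item $X[b]\sim X'[m-b]$ for $0\le b\le m$.
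\item There is an equivalence between the divisors $\{x_0=0\}$ of
$X_{a,m}(Z_0)$ and $X_{a,m}(Z_1)$ for which the bordism class of the
complements is $m\,\delta(W_0,W_1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We regard $C_0$ and $C_1$ as one polarized manifold $C$, with two complex
structures and two homotopic $(\tau-\cL)$-structures. Choose $J_t$ and $g_t$
as in Theorem \ref{thm:DA}, with $k=am$.

Let $E$ be the total space of $L\oplus L^a\to C$, with fiber coordinates
$(y,w)$. The connection lifts $J_t$ to $E$. Put
$\psi=\frac1{2a}\log((1+|y|^2)^a+|w|^2)$ and $\Omega=\omega_C+dd^c\psi$. The
form $d^c\psi$ does not depend on $t$, and $\Omega$ is a curvature form for
$L$. The horizontal and vertical spaces are $\Omega$-orthogonal. The form
$\Omega$ is K\"ahler on the fibers, and on horizontal spaces it equals
$$\frac{(1+|y|^2)^{a-1}}{(1+|y|^2)^a+|w|^2}\;\omega_C .$$
So it is symplectic and compatible with every lifted $J_t$. For $t=0,1$ this
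is the geometry of Section \ref{sec:adapted} over the cone on $C_t$ minus its
vertex, with $y=x_0$. In the affine chart of that cone, $|x|=1/|y|$.

Consider
$$Q_t=\{w^m-y^{am}-g_t=0,\ |y|\le2\}\subset E .$$
These sets lie in a compact set independent of $m$. The antilinear part of the
derivative of the defining section is $-\bbd g_t$, which is bounded. Where
$|g_t|\le\eta$, the horizontal complex linear part is at least a constant
times $\sqrt m$. Where $|g_t|\ge\eta$, one of $|w|^m$ and $|y|^{am}$ is at
least $\eta/2$. Then the vertical part, which is complex linear, is at least a
constant times $m$. So for large $m$ the linear part dominates, and $Q_t$ is a
symplectic submanifold. The same argument applies to $D_t=Q_t\cap\{y=0\}$.
The homotopy of structures on $C$ gives a family of
$(\tau+\cL^a-\cL^{am})$-structures on the $Q_t$.

Near $|y|=2$, the manifold $Q_t$ consists of $m$ graphs which are
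exponentially $C^1$-close to the graphs $w=\zeta y^a$, $\zeta^m=1$. With $L$
trivialized by $y$, its boundary is therefore concave, and it consists of $m$
copies of $M$. Filling $m-b$ of them with $W_0$ and the others with $W_1$
gives a family of polarized manifolds. We claim that the member with $t=0$ is
equivalent to $X[b]$. By symmetry the member with $t=1$ is equivalent to
$X'[m-b]$, which proves (i).

For large $m$, the section $g_0$ is the restriction of a homogeneous
polynomial $g(x)$ of degree $am$. Over the rescaled manifold $(Z_0)_\sigma$,
consider the hypersurface
\begin{equation}\label{eq:family}
w^m=1+\beta\,g(x),\qquad|\beta|\le1 .
\end{equation}
On the cone we have $|g(x)|\le\kappa|x|^{am}$, with a similar bound for the
derivative. Take $\sigma=\sigma_0$ very small. Then the part of
\eqref{eq:family} over $\{|x|\le\frac12\}$ consists of $m$ graphs, which are
almost constant near their boundaries and so are subdomains. For $\beta=1$ the
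complement of these graphs converges smoothly to $Q_0$ as $\sigma\to0$.

Now move $\beta$ from $1$ to a very small nonzero value, avoiding the finitely
many values for which \eqref{eq:family} is singular. Then move $\sigma$ from
$\sigma_0$ to $1$. No singularity appears in the second stage, because the
complex manifold depends only on $\beta\sigma^{am}$. The $m$ graphs remain
subdomains throughout, and they end as the sheets of a regular polynomial
close to $w^m-1$. The claim follows from Lemma \ref{lem:replace}(i).

For (ii), we can keep the divisor $\{x_0=0\}$ smooth during these deformations.
Together with the family $D_t$, this gives the required equivalence. Let
$Q_t^\circ$ be the complement of a tubular neighborhood of $D_t$ in $Q_t$. The
complements of the two divisors are $Q_0^\circ\cup mW_0$ and
$Q_1^\circ\cup mW_1$. The family $Q_t^\circ$ is a bordism over $B'$ between
their union and $m$ copies of $W_0\cup_M-W_1$.
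\end{proof}

\begin{proposition}\label{prop:exchange}
Assume that the maps $Z_i\to B$ are $n$-connected and that
$\delta(W_0,W_1)=0$. Then $X_{a,m}(Z_0)\sim X_{a,m}(Z_1)$ for all large $m$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:connected} and Theorem \ref{thm:stable}, there is a
cobordism $P$ made of $n$-handles such that $W_0\cup P$ and $W_1\cup P$ are
equivalent. Let $F\in\cP_p$ be given by Proposition \ref{prop:adapted} for
$Z_0$ and $P$. For $m\ge p$ choose distinct, very large numbers
$c_1,\dots,c_{m-p}$, and set
$$G_s(x,w)=F(sx,w)\prod_{j=1}^{m-p}(1-w/c_j)\in\cP_m,\qquad s\in[0,1].$$
Each $G_s$ has a sheet near $W_0\times\{0\}$, since the product is close to
$1$ on a large compact set. It also has the distant sheets
$W_0\times\{c_j\}$, since $F(sx,c_j)/(F_pc_j^p)$ is close to $1$ on $W_0$. The
polynomial $G_0$ depends only on $w$ and has simple roots. The zero set of
$G_1$ contains $W_0\cup P$, away from the distant sheets.

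Approximate this path by a path of regular polynomials, which keeps all these
features. Let $b\le m-p$, and replace $b$ of the distant sheets by $W_1$ all
along the path. At $s=0$ we get $X[b]$, and we get $X[b+1]$ if we also replace
the sheet near $W_0\times\{0\}$. At $s=1$ this last replacement does not
change the equivalence class, by Lemma \ref{lem:replace}(iii). Hence
$$X[0]\sim X[1]\sim\dots\sim X[m-p+1].$$
By symmetry there is $p'$, independent of $m$, with $X'[0]\sim X'[b]$ for
$b\le m-p'+1$. For large $m$, Proposition \ref{prop:cap}(i) now gives
$X[0]\sim X[m-p]\sim X'[p]\sim X'[0]$.
\end{proof}

\section{Proof of the main theorem}\label{sec:induction}

Write $Z^{(k)}=X_{1,k}(Z)$. This is a hypersurface of degree $k$ in the cone
over $Z$, so it is embedded in $\CP^{r+1}$, and its hyperplane section
$\{x_0=0\}$ can be taken to be $C^{(k)}$. The projection $Z^{(k)}\to Z$ is
$n$-connected. This is the Lefschetz theorem for the smooth quasi-projective
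variety obtained by removing the vertex from the cone \cite[Part II]{GM}.

\begin{lemma}\label{lem:sweep}
The following equivalences hold:
\begin{enumerate}
\item If $Z$ is a hyperplane section of a projective manifold $Y$, then
$Z^{(m)}$ is equivalent to a smooth hypersurface of degree $m$ in $Y$.
\item $X_{a,m}(Z^{(a)})\sim Z^{(am)}$, through a family in which the divisor
$\{x_0=0\}$ stays smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) put $a=1$. In (ii) let $Y$ be the total space of $L\to Z$. In both
cases we start from a divisor $\{s=0\}\subset Y$ with $s$ a section of $L^a$.
Let $g$ be a generic form of degree $am$ in $(x_0,x)$. In the total space of
$L^a\to Y$, with fiber coordinate $u$, consider the complete intersections
$$\{s=tu,\ u^m=g\}.$$
They are smooth for small $t$, and transverse to $\{x_0=0\}$ in case (ii). For
$t=0$ we get the cyclic cover of $\{s=0\}$. For $t\ne0$ we get the
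hypersurface $\{s^m=t^mg\}\subset Y$. The description as complete
intersections gives the family of structures.
\end{proof}

\begin{theorem}\label{thm:covers}
Let $Z_0,Z_1$ be connected projective manifolds of dimension $n\ge1$, with
very ample line bundles and $\tau$-structures. Assume that the maps
$f_i:Z_i\to B$ are $n$-connected and that $f_{0*}[Z_0]=f_{1*}[Z_1]$ in
$H_{2n}(B;\Q)$. Then $Z_0^{(k)}\sim Z_1^{(k)}$ for all positive multiples $k$
of some integer $k_0$.
\end{theorem}

\begin{proof}
We argue by induction on $n$, for all $B$ at once. Write $W_i^{(a)}$ for the
complement of a tubular neighborhood of $C_i^{(a)}$ in $Z_i^{(a)}$.

\smallskip\noindent\emph{Step 1: there are an integer $a$ and an equivalence
$C_0^{(a)}\sim C_1^{(a)}$ for which $\delta=\delta(W_0^{(a)},W_1^{(a)})$ has
finite order.} By \eqref{eq:rational}, it is enough to make the fundamental
class of $\delta$ vanish in $H_{2n}(B';\Q)$.

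Let $n=1$. Choose $a$ so that the curves $Z_i^{(a)}$ have the same class in
$H_2(B;\Z)$. The finite sets $C_i^{(a)}$ then have the same cardinality, and
paths in $B$ joining their points give an equivalence. The class of $\delta$
in $H_2(B';\Z)$ maps to zero in $H_2(B;\Z)$. By the Gysin sequence it is the
class of the torus lying over some loop in $B$. Inserting this loop, with the
appropriate orientation, into one of the paths makes the class vanish.

Let $n\ge2$. By \eqref{eq:rational} for $B$, there are an integer $s\geq1$ and
an oriented bordism $\cZ\to B$ from $s$ copies of $Z_0$ to $s$ copies of
$Z_1$. Extend the sections $x_0$ to a transverse section of $\cL$ over $\cZ$,
with zero set $\cC$. Let $\cC'$ be the circle bundle of $\cL$ over $\cC$. The
complement of a tubular neighborhood of $\cC$ maps to $B'$, so the closed
manifold
$$\Xi=sW_0\cup\cC'\cup sW_1$$
is null-homologous in $B'$. This remains true if we replace $\cC$ by a
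connected sum of its components, formed along paths in $B$. So we may assume
that $\cC$ is connected.

Form the space $C_0\cup\cC\cup C_1$ by identifying the $s$ copies of each
$C_i$. Attach cells of dimension at most $n$ to it, to obtain a space
$\tilde B$ with an $n$-connected map to $B$. We have $n<2n-1$, and $\cC$ is a
connected $(2n-1)$-manifold whose boundary is nonzero in the homology of
$C_0\sqcup C_1$. Therefore
$H_{2n-1}(\tilde B;\Q)=H_{2n}(\tilde B;\Q)=0$. By the Gysin sequence,
\begin{equation}\label{eq:vanish}
H_{2n}(\tilde B';\Q)=0 .
\end{equation}
The maps $C_i\to B$ are $(n-1)$-connected by the Lefschetz theorem, and hence
so are the maps $C_i\to\tilde B$. The two $C_i$ have the same rational class
in $\tilde B$. The induction hypothesis, applied over $\tilde B$, gives an
integer $a$ and an equivalence $C_0^{(a)}\sim C_1^{(a)}$ over $\tilde B$, and
therefore over $B$.

Let $\Xi^{(a)}$ be the closed manifold representing $\delta$. Using the
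covering maps $W_i^{(a)}\to W_i$, both $\Xi$ and $\Xi^{(a)}$ map to $B'$
through the space $T=W_0\cup\tilde B'\cup W_1$. By \eqref{eq:vanish}, a class
in $H_{2n}(T;\Q)$ is determined by its degrees over $W_0$ and $W_1$. Hence
$s[\Xi^{(a)}]=a[\Xi]$ in $T$, and so $[\Xi^{(a)}]=0$ in $H_{2n}(B';\Q)$.

\smallskip\noindent\emph{Step 2.} Let $t$ be a large multiple of the order of
$\delta$, and put $b=at$. Apply Proposition \ref{prop:cap}(ii) to the
manifolds $Z_i^{(a)}$, with weight $a$ and $m=t$. Together with Lemma
\ref{lem:sweep}(ii), it gives an equivalence $C_0^{(b)}\sim C_1^{(b)}$ for
which
$$\delta(W_0^{(b)},W_1^{(b)})=t\delta=0 .$$

\smallskip\noindent\emph{Step 3.} The maps $Z_i^{(b)}\to B$ are $n$-connected.
So Proposition \ref{prop:exchange} applies to the $Z_i^{(b)}$, with weight
$b$. By Lemma \ref{lem:sweep}(ii) we get $Z_0^{(bm)}\sim Z_1^{(bm)}$ for all
$m$ greater than or equal to some $m_0$. Take $k_0=bm_0$.
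\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (i). Choose $e$ such that both $L_i^e$ are very ample, and choose
smooth members $Z_i\in|L_i^e|$. They satisfy the hypotheses of Theorem
\ref{thm:covers}, for the bundles $\cL^e$ and $\tau-\cL^e$. By that theorem
and Lemma \ref{lem:sweep}(i), the smooth members of $|L_0^{ek}|$ and
$|L_1^{ek}|$ are equivalent for all sufficiently divisible $k$. The resulting
symplectomorphism commutes with the maps to $B$ up to homotopy, so it matches
$L_0$ with $L_1$. This proves (ii), and (ii) clearly implies (iii).

Assume (iii), and use the homotopy equivalence to identify the two members
with one space $X$. It preserves the fundamental class, because
$c_1(L_i)^n>0$ on both. The bundles $TX\oplus L^k$ and $L$ define a map
$X\to BU\times\CP^\infty$ which extends to each $Y_i$. Factor it as
$X\to B\to BU\times\CP^\infty$, where the first map is $n$-connected and the
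second is a fibration whose fiber has $\pi_j=0$ for $j\ge n$. The pairs
$(Y_i,X)$ are $n$-connected, so obstruction theory extends $X\to B$ to lifts
$f_i:Y_i\to B$. These are $n$-connected, and
$k\,f_{i*}(c_1(L_i)\cap[Y_i])$ is the image of $[X]$ for both values of $i$.
This proves (i).
\end{proof}

\section{Complete intersections}\label{sec:ci}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
Let $Z=X_n(\mathbf d)$, so that $Z^{(k)}=X_n(\mathbf d,k)$. A generic linear
projection $f:Z\to B=\CP^n$ has degree $\prod d_j$, and it is $n$-connected by
the Lefschetz theorem. With $\cL=\mathcal O(1)$, the stable tangent bundle of
$Z$ is the pullback of
$$\tau(\mathbf d)=(n+1)\cL+\sum\nolimits_j(\cL-\cL^{d_j}).$$
The K-theory of $\CP^n$ is torsion free. So the stable class of
$\tau(\mathbf d)$ is determined by its Chern character, that is, by the sums
in \eqref{eq:data}. If \eqref{eq:data} holds, Theorem \ref{thm:covers}
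therefore gives the symplectomorphisms. Conversely, a symplectomorphism
preserves the numbers $\int\omega^n$ and $\int\mathrm{ch}_i\,\omega^{n-i}$,
and these determine the quantities in \eqref{eq:data}.

It remains to find solutions of \eqref{eq:data}. By Prouhet's theorem there
are two different sets $U,V$ of positive integers, of the same size, with the
same sums of $i$-th powers for $i\le n$. The multisets $\mathbf u=U\sqcup2V$
and $\mathbf v=V\sqcup2U$ have the same product and the same power sums. They
are different, as one sees by doubling the largest element which lies in just
one of $U,V$. Entries equal to $1$ do not affect \eqref{eq:data} and can be
dropped. Taking $j$ copies of $\mathbf u$ and $s-j$ copies of $\mathbf v$, for
$0\le j\le s$, gives $s+1$ different multidegrees satisfying \eqref{eq:data}.
We append a common, sufficiently divisible $k$ to all of them.
\end{proof}

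For example, take $U=\{1,5,8,12\}$ and $V=\{2,3,10,11\}$. We find that the
threefolds
$$X_3(4,5,6,8,12,20,22,k)\quad\text{and}\quad
X_3(2,2,3,10,10,11,16,24,k)$$
are symplectomorphic for all sufficiently divisible $k$. We do not know
whether the extra degree $k$ is needed.

\end{document}
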